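\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\bra{\langle}
\def\ket{\rangle}
\def\one{\mathbf{1}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cS{{\mathcal S}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\cY{{\mathcal Y}}
\def\ct{\tilde{c}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\pagestyle{plain}

\title{Uniform truncation and boundedness for rational vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the strongly rational vertex algebras with a given number of simple modules and bounded effective central charge. We prove that only finitely many characters occur among them, that they are strongly generated in bounded weight, and that they are the fibers of finitely many algebraic families. In particular, H\"ohn's conjecture that a genus of vertex algebras is finite holds up to deformation. For holomorphic vertex algebras the bounds are explicit: a holomorphic vertex algebra of central charge $c$ is strongly generated in weights at most $c/4$.
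\end{abstract}

\maketitle

\section{Introduction}

The classification of rational, $C_2$-cofinite vertex algebras is one of the central open problems of the subject. Besides lattice and affine vertex algebras, the known examples include the exceptional $\cW$-algebras \cite{Ar, Mc}, finite orbifolds \cite{CM, Ri}, and many cosets. A complete list cannot be expected, since it would contain all even positive definite lattices. For lattices, the substitute for a list is reduction theory: there are finitely many of a given rank and determinant.

H\"ohn \cite{Ho} proposed the analogous statement for vertex algebras. He defined the {\it genus} of a rational vertex algebra by its central charge and its modular tensor category, and conjectured that each genus is finite. On the categorical side, there are finitely many modular categories with a given number of simple objects \cite{BNRW}. On the vertex algebra side, the conjecture is known in cases of small central charge, where a classification is available \cite{Sch, EMS, MuR}. There are also finiteness results for a finer equivalence relation defined by lattice data \cite{Mo, MR}. As far as we know, it has not been shown for any $c\geq 48$ that the holomorphic vertex algebras of central charge $c$ have only finitely many characters.

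Two quantities have to be controlled. The first is the dimension of the low weight spaces, which modular invariance alone does not bound. The second is the weight of the generators. Every $C_2$-cofinite vertex algebra has a finite strong generating set \cite{LiII, GN}, but this gives no bound that is uniform in the algebra. A striking uniform bound was found by Arakawa, Creutzig and Linshaw \cite{ACL}. They identified a series of principal rational $\cW(\mathfrak{sl}_{2\ell})$-algebras with cosets of Bershadsky-Polyakov algebras, and deduced that these are of type $\cW(2,3,4,5,6,7)$ for all $\ell>3$. They call this {\it uniform truncation}. Results of this kind have depended on explicit decoupling relations, found one family at a time.

In this paper we bound both quantities for all strongly rational vertex algebras. The {\it effective central charge} of such an algebra is $\ct = c-24h_{\min}$, where $h_{\min}$ is the smallest conformal weight of a simple module \cite{DMII}. If no module has negative weight, for instance if the algebra is holomorphic, then $\ct=c$. Let $\cS(r,C)$ denote the set of isomorphism classes of strongly rational vertex algebras with $r$ simple modules and $\ct\leq C$. In Section \ref{sect:characters} we obtain

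\begin{thm}\label{thm:A} Only finitely many central charges, conformal weights and characters of simple modules occur among the members of $\cS(r,C)$. \end{thm}

In Section \ref{sect:truncation} we show that uniform truncation is a general phenomenon.

\begin{thm}\label{thm:B} There is an integer $N=N(r,C)$ such that every $V\in\cS(r,C)$ satisfies $V_n\subset C_2(V)$ for all $n>N$. In particular, $V$ is strongly generated in weights at most $N$, and only finitely many types $\cW(d_1,\dots,d_s)$ occur in $\cS(r,C)$. \end{thm}

Neither hypothesis can be dropped. The lattice vertex algebras $V_{\sqrt{2m}\Z}$ have $\ct=1$ and need generators of weight $m$, and the tensor powers of $V_{E_8}$ have $r=1$ and unbounded $C_2$-algebras. In Section \ref{sect:families} we combine these two theorems to get our main result.

\begin{thm}\label{thm:C} There is a reduced scheme of finite type over $\C$, and a flat family of vertex algebras over it, whose fibers are exactly the members of $\cS(r,C)$. Moreover, $\cS(r,C)$ is either finite or uncountable, and only finitely many of its members are rigid. \end{thm}

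Here a vertex algebra is {\it rigid} if it has no nontrivial first-order deformation. Theorem \ref{thm:C} says that $\cS(r,C)$ is finite up to deformation, and so is every genus of vertex algebras whose modules have nonnegative weights. We do not prove finiteness up to isomorphism. That would now follow from the conjecture that strongly rational vertex algebras are rigid (see \cite{LQ}), or merely from their countability.

The constant $N(r,C)$ comes from a compactness argument and is not effective. For holomorphic vertex algebras, Section \ref{sect:holomorphic} gives explicit bounds.

\begin{thm}\label{thm:D} Let $V$ be a holomorphic vertex algebra of central charge $c$.
\begin{enumerate}
\item $V_n\subset C_2(V)+L_{-2}V$ for all $n>c/4$, and this bound is sharp for every $c$. In particular, $V$ is strongly generated in weights at most $c/4$.
\item $V_n\subset C_2(V)$ for all $n>2c/3$.
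\item If $c=24k>0$, then $\dim (V_0\oplus\cdots\oplus V_k)\leq 4(k+1)^7e^{4\sqrt{3}\pi k}$.
\end{enumerate}
\end{thm}

The proofs rest on two estimates. The first is a packing inequality (Lemma \ref{lem:packing}). It says that the square of the number of states up to level $n$ is controlled by the number of states up to level about $4n$. Since modularity makes the second number linear in the first, both are bounded. This is a quantitative form of the nonvanishing lemma of Dong and Mason \cite{DMI}. The second estimate (Lemma \ref{lem:torus}) says that a primary field of level $n$ has a nonzero matrix element between states of total level at most about $n/2$. It comes from evaluating torus two-point functions at the points of order two. Both estimates use Wronskians, in the way introduced by Mathur, Mukhi and Sen \cite{MMS}; see also \cite{Ma}. Their analytic input is the work of Zhu \cite{Zh} and Huang \cite{HuI, HuII}. Unitarity is not used.

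These results also bear on the modular bootstrap. At a fixed central charge there are often infinitely many vector-valued modular functions with nonnegative integer coefficients \cite{ChM}. By Theorem \ref{thm:A}, all but finitely many of them fail to be characters of vertex algebras. Theorem \ref{thm:C} can be viewed as a chiral counterpart of the precompactness of spaces of conformal field theories predicted by Kontsevich and Soibelman \cite{KS}. Finally, the $\cW$-algebras of \cite{ACL} have $\ct<3$ but unbounded $r$, so their truncation is stronger than Theorem \ref{thm:B} requires. It would be interesting to know whether the {\it number} of strong generators can be bounded in terms of $\ct$ alone.

\section{Vertex algebras}

By a vertex algebra we mean a vertex operator algebra $V=\bigoplus_{n\geq0}V_n$ over $\C$ with $V_0=\C\one$ and $\dim V_n<\infty$. Our conventions are those of \cite{FHL}. We write $Y(u,z)=\sum u_{(n)}z^{-n-1}$, and $\omega$ for the conformal vector.

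Let $C_2(V)$ be the span of the vectors $u_{(-2)}v$. It contains $L_{-1}V$ and all $u_{(-j)}v$ with $j\geq2$. The quotient $R_V=V/C_2(V)$ is a graded commutative algebra under $u_{(-1)}v$. A graded subspace whose image generates $R_V$ strongly generates $V$ \cite{LiII}. We say that $V$ is of type $\cW(d_1,\dots,d_s)$ if it has a minimal strong generating set with these weights. If $V$ has a nonzero invariant bilinear form, its radical is the maximal proper ideal \cite{LiI}.

We call $V$ {\it strongly rational} if it is simple, self-contragredient, rational and $C_2$-cofinite. Its simple modules are denoted by $M^0=V,M^1,\dots,M^{r-1}$, and $M^{i^*}\cong (M^i)'$ is the contragredient of $M^i$. If $r=1$ we call $V$ {\it holomorphic}. We write $M^i=\bigoplus_{n\geq0}M^i_n$, where $L_0$ acts on $M^i_n$ by $h_i+n$ and $M^i_0\neq0$. Vectors in $M^i_n$, and covectors in its dual, are said to have {\it level} $n$. The characters are
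$$\chi_i(\tau)=\tr_{M^i}q^{L_0-c/24}=O(q^{-\ct/24}),\qquad q=e^{2\pi i\tau}.$$
We shall use the following results.

\begin{thm}\label{thm:known}
\begin{enumerate}
\item If $V$ is strongly rational, its modules form a modular tensor category, and $c$ and the $h_i$ are rational. The vector $(\chi_i)$ transforms under a representation $\rho$ of $SL_2(\Z)$ for which $\rho(S)$ and $\rho(T)$ are scalar multiples of the categorical $S$ and $T$ matrices \cite{Zh, DLM, HuIII}.
\item There are finitely many modular categories with $r$ simple objects, up to equivalence \cite{BNRW}.
\item If $U$ is any $C_2$-cofinite vertex algebra, the $SL_2(\Z)$-translates of its character span a space of dimension at most $\dim R_U$ \cite{Zh, DLM}.
\item A simple, self-contragredient, $C_2$-cofinite vertex algebra with semisimple Zhu algebra is rational \cite{Mc}.
\end{enumerate}
\end{thm}

In (1), the relations of $SL_2(\Z)$ leave finitely many choices for the two scalars. So by (2), only finitely many $\rho$ occur for a given $r$. Statement (3) holds because the one-point functions of a basis of $R_U$ satisfy Zhu's first-order system of modular differential equations.

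For an intertwining operator $\cY$, a covector $x_1$ and vectors $x_2,x_3$, we set
$$\bra x_1,x_2,x_3\ket_{\cY}=\bra x_1,\cY(x_2,1)x_3\ket .$$
We refer to the three arguments as the {\it output}, {\it field} and {\it input} slots. By the symmetries of intertwining operators \cite{FHL}, there are intertwining operators $\cY'$ and $\cY''$ such that
\begin{equation}\label{eq:sym}
\bra x_1,x_2,x_3\ket_{\cY}=\bra e^{L_1}x_1,\cY'(x_3,-1)x_2\ket=\bra \cY''(e^{L_1}e^{\pi iL_0}x_2,1)x_1,x_3\ket .
\end{equation}
Since $L_1$ lowers the level, this has two consequences.

\begin{lemma}\label{lem:sym}
\begin{enumerate}
\item Let $x$ be a homogeneous vector in a simple module. Suppose that $x$, placed in the output slot or in the input slot, gives zero for every intertwining operator and every pair of remaining arguments of total level at most $\ell$. Then the same holds when $x$ is placed in the field slot.
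\item Let $\cY$ be a nonzero intertwining operator from $M'\otimes M$ to $V$, with $M$ simple. Then $b(x,y)=\bra \one^*,x,y\ket_{\cY}$ is a nonzero multiple of $\bra e^{L_1}e^{\pi iL_0}x,e^{L_1}y\ket$. In particular, $b$ is nondegenerate on $M'_{\leq n}\times M_{\leq n}$ for all $n$.
\end{enumerate}
\end{lemma}

\section{Four-point functions}\label{sect:fourpoint}

Fix a modular category $\cC$ with simple objects $0,\dots,r-1$, and fix rational numbers $h_i$. Choose a basis $\{\alpha\}$ of each space $\Hom(i\otimes j,k)$, taking the unit constraint when $i=0$. A {\it marked} vertex algebra is a strongly rational $V$ together with a ribbon equivalence from $\cC$ to its module category, such that $M^i$ has conformal weight $h_i$. The marking provides bases $\cY_\alpha$ of the spaces of intertwining operators, which include the module maps $Y_{M^j}$. We write $\bra x_1,x_2,x_3\ket_\alpha$ for their matrix elements.

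Let $x_1$ be a covector and $x_2,x_3,x_4$ vectors in simple modules, with levels $n_a$ and weights $\Delta_a$. Define
\begin{equation}\label{eq:stu}
\begin{split}
s_{\alpha\beta}(m)&=\sum_e\bra x_1,x_2,e\ket_\alpha\bra e^*,x_3,x_4\ket_\beta,\\
t_{\alpha\beta}(m)&=\sum_e\bra x_1,e,x_4\ket_\alpha\bra e^*,x_2,x_3\ket_\beta,\\
u_{\alpha\beta}(m)&=\sum_e\bra x_1,x_3,e\ket_\alpha\bra e^*,x_2,x_4\ket_\beta .
\end{split}
\end{equation}
Here $e$ runs over a basis of $M^p_m$, where $M^p$ is the intermediate module of the pair $(\alpha,\beta)$, and $e^*$ is the dual basis. These numbers are the coefficients of the three expansions of the four-point function:
\begin{align*}
\bra x_1,\cY_\alpha(x_2,1)\cY_\beta(x_3,z)x_4\ket&=\sum_m s_{\alpha\beta}(m)\,z^{h_p+m-\Delta_3-\Delta_4},\\
\bra x_1,\cY_\alpha(\cY_\beta(x_2,1-z)x_3,z)x_4\ket&=\sum_m t_{\alpha\beta}(m)\,(1-z)^{h_p+m-\Delta_2-\Delta_3}z^{\Delta_1-\Delta_4-h_p-m},\\
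\bra x_1,\cY_\alpha(x_3,z)\cY_\beta(x_2,1)x_4\ket&=\sum_m u_{\alpha\beta}(m)\,z^{\Delta_1-\Delta_3-h_p-m}.
\end{align*}
By \cite{HuI}, these series converge near $0$, $1$ and $\infty$ respectively, and extend to multivalued holomorphic functions on $\C\setminus\{0,1\}$. Fix branches on the upper half plane. Then the three families of functions are related by invertible constant matrices. By the construction of the tensor category, these matrices are given by the associativity and braiding isomorphisms of $\cC$, so they are the same for all marked vertex algebras.

Let $d_0$ be the largest dimension of a space $\Hom(i_2\otimes i_3\otimes i_4,i_1)$. It bounds the size of each family. Put
$$K=\lfloor 4h_{\max}-3h_{\min}+(d_0-1)/2\rfloor .$$
For holomorphic vertex algebras, $d_0=1$ and $K=0$.

\begin{lemma}\label{lem:crossing} Let $\ell_s,\ell_t,\ell_u$ be nonnegative integers such that
$$\ell_s+\ell_t+\ell_u>n_1+n_2+n_3+n_4+K.$$
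Then each of the numbers \eqref{eq:stu} is a linear combination of the $s_{\alpha\beta}(m)$ with $m<\ell_s$, the $t_{\alpha\beta}(m)$ with $m<\ell_t$, and the $u_{\alpha\beta}(m)$ with $m<\ell_u$. The coefficients depend on the labels and levels of the $x_a$, but not on the $x_a$ themselves or on the marked vertex algebra.
\end{lemma}

\begin{proof} Let $\cE$ be the vector space of all collections of numbers $s_{\alpha\beta}(m)$, $t_{\alpha\beta}(m)$, $u_{\alpha\beta}(m)$ whose series converge, extend, and are related as above. This space does not depend on $V$. It suffices to show that an element of $\cE$ is zero if the listed coordinates vanish.

Suppose not, and let $d\geq1$ be the dimension of the span of its functions. This span is stable under the monodromy around $0$ and $1$, which is diagonal in the first and second family respectively. Its elements vanish at $0$, $1$ and $\infty$ to orders at least
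$$e_0=h_{\min}+\ell_s-\Delta_3-\Delta_4,\quad e_1=h_{\min}+\ell_t-\Delta_2-\Delta_3,\quad e_\infty=h_{\min}+\ell_u-\Delta_1+\Delta_3 .$$
The Wronskian of a basis is therefore of the form $z^a(1-z)^bP(z)$, with $P$ a nonzero polynomial and
$$a\geq de_0-\tbinom d2,\qquad b\geq de_1-\tbinom d2,\qquad a+b+\deg P\leq-de_\infty-\tbinom d2 .$$
Hence $e_0+e_1+e_\infty\leq(d-1)/2$. On the other hand,
$$e_0+e_1+e_\infty=\ell_s+\ell_t+\ell_u+3h_{\min}-\textstyle\sum_a\Delta_a ,$$
and this exceeds $(d_0-1)/2$ by hypothesis.
\end{proof}

For a marked vertex algebra, let $D(n)=\max_i\dim M^i_{\leq n}$.

\begin{lemma}\label{lem:packing} For all $n\geq0$, we have $D(n)^2\leq d_0(n+1)^4D(4n+K)$. \end{lemma}

\begin{proof} Let $M$ be a simple module with $\dim M_{\leq n}=D(n)$, and take $x_1,x_2\in M'_{\leq n}$ and $x_3,x_4\in M_{\leq n}$. We regard the expressions \eqref{eq:stu} as bilinear pairings between $x_1\otimes x_2$ and $x_3\otimes x_4$.

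The coefficient $t_{\alpha\beta}(0)$ with intermediate module $V$ is $\bra x_1,x_4\ket\,b(x_2,x_3)$. By Lemma \ref{lem:sym}(2), this pairing has rank $D(n)^2$. It is a sum of $(n+1)^4$ blocks, one for each choice of the four levels. Apply Lemma \ref{lem:crossing} with $\ell_s=4n+K+1$ and $\ell_t=\ell_u=0$. Then each block is a linear combination of the pairings $s_{\alpha\beta}(m)$ with $m\leq4n+K$. Since $s_{\alpha\beta}(m)$ factors through $M^p_m$, each block has rank at most $d_0D(4n+K)$.
\end{proof}

\section{The characters of rational vertex algebras}\label{sect:characters}

Let $\HH$ be the upper half plane. For $\gamma\in SL_2(\Z)$ let $j(\gamma,\tau)$ be the usual automorphy factor, and for real $w$ put $(f|_w\gamma)(\tau)=j(\gamma,\tau)^{-w}f(\gamma\tau)$, using any branch of the power. All estimates below are as $\operatorname{Im}\tau\to\infty$, in vertical strips of bounded width. We need the valence inequality in the following form.

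\begin{lemma}\label{lem:valence} Let $\cF_1,\dots,\cF_s$ be $d$-dimensional spaces of holomorphic functions on $\HH$, with $d\geq 1$, which are permuted by the operators $|_w\gamma$. Suppose that $\cF_a$ has a basis $f_{a,1},\dots,f_{a,d}$ with $f_{a,j}=O(|q|^{e_{a,j}})$. Then
$$\sum_{a,j}e_{a,j}\leq\frac{sd(w+d-1)}{12}.$$
\end{lemma}

\begin{proof} Let $f$ be the product of the $s$ Wronskians, and let $k=sd(w+d-1)$. Then $f\neq0$, and each $f|_k\gamma$ is a constant multiple of $f$. The absolute values of these constants define a homomorphism $SL_2(\Z)\to\mathbb{R}_{>0}$, which must be trivial. So $|f/\eta^{2k}|$ is invariant. By Cauchy's estimates, $f=O(|q|^e)$ with $e=\sum e_{a,j}$. If $e>k/12$, then $f/\eta^{2k}$ tends to zero at the cusp, and it vanishes by the maximum principle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}] We may assume $C\geq0$. By Theorem \ref{thm:known}, we may fix the category $\cC$ and the representation $\rho$. Let $\mathcal{M}$ be the space of holomorphic vector-valued functions on $\HH$ which transform under $\rho$ in weight zero and are $O(|q|^{-C/24})$. It contains $(\chi_i)$ for each of our vertex algebras.

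Apply Lemma \ref{lem:valence} to the span of the components of an element of $\mathcal{M}$. It shows that every nonzero component has leading exponent at most
$$E=\frac{r(r-1)}{12}+\frac{(r-1)C}{24}.$$
In particular $h_i-c/24$ lies in $[-C/24,E]$. It is determined modulo $\Z$ by $\rho(T)$, and $h_0=0$. So there are finitely many possibilities for $c$ and the $h_i$, and we fix these as well.

The same bound shows that an element of $\mathcal{M}$ is determined by its coefficients of exponent at most $E$. For $(\chi_i)$, these are dimensions of spaces $M^i_n$ with $n\leq n_0=\lfloor E+C/24\rfloor$. Every other coefficient is a fixed linear function of them. Hence there are constants $A_m$, independent of $V$, with $D(m)\leq A_mD(n_0)$. By Lemma \ref{lem:packing},
$$D(n_0)^2\leq d_0(n_0+1)^4A_{4n_0+K}\,D(n_0).$$
So $D(n_0)$ is bounded. The integers which determine $(\chi_i)$ therefore take finitely many values.
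\end{proof}

\section{Two-point functions on the torus}\label{sect:torus}

Let $V$ be strongly rational. Let $\mathsf{U}=\mathsf{R}\,(2\pi i)^{L_0}$, where $\mathsf{R}=\exp(\sum_{m\geq1}a_mL_m)$, be the operator which implements the change of coordinate $z\mapsto e^{2\pi iz}-1$. We have $a_2=-1/12$. For a primary vector $x$ of weight $\Delta$ and any intertwining operator $\cY$,
\begin{equation}\label{eq:coord}
\mathsf{U}\,\cY(x,z)\,\mathsf{U}^{-1}=(2\pi ie^{2\pi iz})^{\Delta}\,\cY(x,e^{2\pi iz}-1).
\end{equation}

Fix homogeneous vectors $x\in M^k$ and $y\in M^{k^*}$, and let $w=\wt x+\wt y$. With $\zeta=e^{2\pi iz}$, consider the series
\begin{align}
F(z,\tau)&=\tr_{M^i}\cY_1(\mathsf{U}x,1)\,\zeta^{L_0}\,\cY_2(\mathsf{U}y,1)\,(q/\zeta)^{L_0}q^{-c/24},\label{eq:F}\\
G(z,\tau)&=\tr_{M^i}\cY_3\big(\mathsf{U}\,\cY_4(x,-z)y,1\big)\,q^{L_0-c/24},\label{eq:G}
\end{align}
for all $i$ and all intertwining operators of the appropriate types, with simple intermediate modules.

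\begin{thm}[Huang \cite{HuII}]\label{thm:huang} The series \eqref{eq:F} converge for $0<\operatorname{Im}z<\operatorname{Im}\tau$, and the series \eqref{eq:G} converge for small $z\neq0$. They extend to multivalued holomorphic functions on $\{(z,\tau)\mid z\notin\Z+\Z\tau\}$. Either family spans the space $\cF$ of all their branches. The space $\cF$ is stable under $z\mapsto z+1$, under $z\mapsto z+\tau$, and under
$$F(z,\tau)\mapsto j(\gamma,\tau)^{-w}F\big(z/j(\gamma,\tau),\gamma\tau\big),\qquad\gamma\in SL_2(\Z).$$
\end{thm}

The dimension of $\cF$ is bounded by a number $d_1$ which depends only on the fusion rules. For holomorphic vertex algebras, $d_1=1$.

\begin{lemma}\label{lem:torus} Let $x\in M^k_n$ be a nonzero primary vector. Then $\bra x_1,x,x_3\ket_{\cY}\neq0$ for some intertwining operator $\cY$ and some homogeneous $x_1,x_3$ of total level at most
$$\frac n2+\frac{h_k}2+\frac{\ct}8+\frac{d_1-1}4 .$$
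\end{lemma}

\begin{proof} Let $\ell$ be the least total level for which some such matrix element is nonzero. Choose $y\in M^{k^*}_n$ with $b(x,y)\neq0$. This is possible by Lemma \ref{lem:sym}(2), since $x$ is primary. Then $w=2(h_k+n)$. Restrict the functions in $\cF$ to the three points of order two,
$$z=\tfrac12,\qquad z=\tfrac\tau2,\qquad z=\tfrac{1+\tau}2 .$$
This gives three spaces $\cF_1,\cF_2,\cF_3$ of holomorphic functions on $\HH$. By Theorem \ref{thm:huang}, the operators $|_w\gamma$ permute them transitively. So they have the same dimension $d\leq d_1$.

For $\cF_2$ and $\cF_3$ we use \eqref{eq:F}, with $|\zeta|=|q|^{1/2}$. Since $\mathsf{U}x$ is a multiple of $x$, only pairs of states of total level at least $\ell$ contribute. So these functions are $O(|q|^{\ell/2-\ct/24})$.

For $\cF_1$ we use \eqref{eq:G}. We have $G=z^aq^{h_i-c/24}g(z,q)$, where $g$ is single-valued and holomorphic for $0<|z|<1$ and $0<|q|<e^{-2\pi}$. The coefficient of each power of $z$ in $g$ is a power series in $q$. So $g$ extends holomorphically across $q=0$, and the functions in $\cF_1$ are $O(|q|^{-\ct/24})$.

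Now take $i=0$, $\cY_3=Y$, and let $\cY_4$ take values in $V$. The coefficient of $q^{-c/24}$ in $G$ is $\bra\one^*,\mathsf{U}\cY_4(x,-z)y\ket$. By Lemma \ref{lem:sym}(2), $b(x,y')=0$ whenever $y'$ has level less than $n$. So by \eqref{eq:coord}, this coefficient is a nonzero multiple of $b(x,y)(\sin\pi z)^{-w}$. It does not vanish at $z=1/2$, and hence $d\geq1$.

Lemma \ref{lem:valence} now gives
$$2d\Big(\frac\ell2-\frac{\ct}{24}\Big)-\frac{d\,\ct}{24}\leq\frac{3d(2h_k+2n+d-1)}{12},$$
which is the required inequality.
\end{proof}

\section{Holomorphic vertex algebras}\label{sect:holomorphic}

In this section $V\neq\C$ is holomorphic, so that $c$ is a positive multiple of $8$. We identify $V$ with $V'$ by the invariant form. Suppose that $\phi\in V_n$ is orthogonal to $C_2(V)$. If $\wt u+\wt v<n$, the weight $n$ component of $Y(u,1)v$ is $u_{(-j)}v$ with $j\geq2$, and is therefore orthogonal to $\phi$. By Lemma \ref{lem:sym}(1),
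\begin{equation}\label{eq:vanish}
\bra u,Y(\phi,1)v\ket=0\qquad\text{whenever }\wt u+\wt v<n.
\end{equation}
Also $L_m\phi=0$ for $m=1$ and for $m\geq3$, and $L_2\phi$ is again orthogonal to $C_2(V)$.

\begin{lemma}\label{lem:omega} We have $\omega^k=0$ in $R_V$ for all $k>5c/24$. \end{lemma}

\begin{proof} Suppose that $\omega^k\neq0$. Then there is $\phi\in V_{2k}$, orthogonal to $C_2(V)$, with $L_2^k\phi=\one$. Put $\phi_j=L_2^j\phi$ and
$$t_j=\tr_VY(\phi_j,1)q^{L_0-c/24},\qquad Z_j=\tr_VY(\mathsf{R}\phi_j,1)q^{L_0-c/24}.$$
By \eqref{eq:vanish}, $t_j=O(q^{k-j-c/24})$. By Zhu's theorem \cite{Zh}, $Z_j$ is holomorphic on $\HH$ and modular of weight $2(k-j)$, with the same multiplier as $Z_k=\chi_0$. On the span of the $\phi_j$, the operator $\mathsf{R}$ acts as $\exp(a_2L_2)$. Therefore
$$P(s)=\sum_{j=0}^k\frac{s^j}{j!}Z_j=\sum_{j=0}^k\frac{(s+a_2)^j}{j!}t_j .$$

Let $g=-a_2E_6/E_4$, where $E_4$ and $E_6$ are the Eisenstein series with constant term $1$. Then $g$ has weight $2$, and $g+a_2=O(q)$. Let $m\geq0$ be the multiplicity of $g$ as a root of $P$.

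Since $E_4$ and $E_6$ have no common zero, Gauss's lemma shows that $(E_4s+a_2E_6)^m$ divides $P$ with a quotient whose coefficients are holomorphic. Comparing leading coefficients, we see that $\chi_0/E_4^m$ is holomorphic on $\HH$. It has weight $-4m$ and order $-c/24$, so Lemma \ref{lem:valence} gives $m\leq c/8$.

On the other hand, $E_4^{k-m}P^{(m)}(g)$ is nonzero and holomorphic on $\HH$. It has weight $6(k-m)$ by the first expression for $P$, and it is $O(q^{k-m-c/24})$ by the second. So Lemma \ref{lem:valence} gives $k-m\leq c/12$. Adding the two inequalities, we get $k\leq5c/24$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}] (1) A nonzero vector $\phi\in V_n$ orthogonal to $C_2(V)+L_{-2}V$ is primary. By \eqref{eq:vanish} and Lemma \ref{lem:torus}, we have $n\leq n/2+c/8$, that is, $n\leq c/4$. Hence $R_V$ is generated by $\omega$ and the elements of weight at most $c/4$. Since $c/4\geq2$, the statement on strong generation follows.

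For sharpness, let $V=V_L$ with $L=E_8^m$. Let $\lambda\in L$ have norm $4$ in each factor, so that $e^\lambda$ has weight $2m=c/4$. It has the lowest weight among the vectors of charge $\lambda$, so it suffices to show that $C_2(V)$ contains no nonzero vector of this charge and weight. Such a vector would require $\lambda=\mu+\nu$ with $(\mu,\nu)\geq1$. Then $\mu-\nu$ would be shorter than $\lambda$, whereas $\lambda$ is a shortest vector of $\lambda+2L$.

(2) By (1) and Lemma \ref{lem:omega}, $R_V$ is spanned by the elements $\omega^ju$ with $j\leq5c/24$ and $\wt u\leq c/4$. These have weight at most $2c/3$.

(3) Let $J_m=q^{-m}+O(q)$ be the $m$th Faber polynomial in the $j$-function, with $J_0=1$. Then $\chi_0=\sum_{m=0}^k\dim V_{k-m}\,J_m$. The $n$th coefficient of $j$ is at most $e^{4\pi\sqrt n}$ for $n\geq 1$ \cite{BP}. By the Hecke relations, the $n$th coefficient of $J_m$ is then at most $m^2e^{4\pi\sqrt{mn}}$. Hence $D(4k)\leq4k^3e^{4\sqrt3\pi k}D(k)$. Now apply Lemma \ref{lem:packing}, with $d_0=1$ and $K=0$.
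\end{proof}

\section{Uniform truncation}\label{sect:truncation}

We now turn to Theorem \ref{thm:B}. We first show that $C_2$-cofiniteness can be checked in a finite range of weights. We then show that the structure constants in that range depend algebraically on finitely many parameters, whose number does not depend on the range.

\begin{lemma}\label{lem:compare} For every $D$ there is an integer $N_1=N_1(r,C,D)$ with the following property. Let $V\in\cS(r,C)$, and let $U$ be a vertex algebra of the same central charge with $\dim R_U\leq D$. Suppose that $\dim U_n\leq\dim V_n$ for all $n$, with equality for $n\leq N_1$. Then equality holds for all $n$. \end{lemma}

\begin{proof} By Theorem \ref{thm:A} we may fix $c$ and the characters of $V$. Let $f$ be the difference of the characters of $V$ and $U$, and suppose that $f\neq0$. By Theorem \ref{thm:known}, the translates of $f$ span a space of dimension $d\leq D+r$. This space is spanned by the translates under words of length at most $D+r$ in $S$ and $T$. These form a finite set of matrices which does not depend on $U$.

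The coefficients of $f$ lie between $0$ and those of $\chi_0$, so $|f(\tau)|\leq\chi_0(i\operatorname{Im}\tau)$. By modularity, $\chi_0(it)\leq Ae^{A(t+1/t)}$ for some constant $A$ and all $t>0$. So there is a constant $A'$, independent of $U$, such that every translate of $f$ is $O(|q|^{-A'})$. Since $f=O(q^{N_1-c/24})$, Lemma \ref{lem:valence} gives
$$N_1-c/24-(d-1)A'\leq d(d-1)/12 .$$
This is false when $N_1$ is large enough.
\end{proof}

Given $N\geq2$, let $S=V_1\oplus\cdots\oplus V_N$. By a {\it word} we mean a vector $s^1_{(n_1)}\cdots s^k_{(n_k)}\one$ with homogeneous $s^i\in S$. Its {\it degree} is $\sum_i\wt s^i$. We call it a {\it monomial} if all $n_i<0$. The degree of a monomial is at most its weight.

\begin{lemma}\label{lem:window} For every $N\geq2$ there is an integer $N_1\geq2N$ with the following property. If $V\in\cS(r,C)$ satisfies $V_n\subset C_2(V)$ for $N<n\leq N_1$, then it does so for all $n>N$. \end{lemma}

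\begin{proof} By Theorem \ref{thm:A}, there is a bound $D$ for $\dim V_{\leq N}$. Take $N_1\geq2N$ as in Lemma \ref{lem:compare}, and let $U\subset V$ be the span of the monomials.

First, $V_n\subset U$ for $n\leq N_1$. This is clear for $n\leq N$. For larger $n$ we may assume by induction that $V_n$ is spanned by vectors $u_{(-j)}v$, with $j\geq2$ and $u$ a monomial. If $u=s_{(-m)}u'$, the iterate formula expresses $u_{(-j)}v$ through vectors $s_{(-m-i)}v'$, with $v'$ of weight less than $n$, and vectors $u'_{(-m-j-i)}s_{(i)}v$. The former lie in $U$. The latter do so by induction on the length of $u$.

Next, every word lies in $U$. Indeed, for $s,s'\in S$ and $j\geq0$, the vector $s_{(j)}s'$ has weight less than $\wt s+\wt s'\leq2N$. So it is a combination of monomials of degree less than $\wt s+\wt s'$. Interchanging two adjacent modes therefore changes a word by words of smaller degree. Moving the nonnegative modes to the right, and using induction on the degree, we can {\it straighten} every word into a combination of monomials.

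Thus $U$ is a vertex subalgebra, and $R_U$ is generated in weights at most $N$. Since $U$ contains $V_{\leq2N}$, the algebra $R_U$ vanishes in weights $N+1,\dots,2N$. It therefore vanishes in all weights above $N$, and $\dim R_U\leq D$. By Lemma \ref{lem:compare}, $U=V$.
\end{proof}

For the rest of this section we fix the category $\cC$, the central charge, the conformal weights and the characters. By Theorem \ref{thm:A}, there are finitely many choices. We discard the trivial algebra $V=\C$. A {\it framing} of a marked vertex algebra is a choice of basis of each $M^i_n$, such that $\one$ and $\omega$ are the first basis vectors of $V_0$ and $V_2$.

Let $\mathbf{x}_n(V)$ be the list of all matrix elements $\bra e_1^*,e_2,e_3\ket_\alpha$ between basis vectors of level at most $n$. It is a point of an affine space $\mathbb{A}_n$ which does not depend on $V$. For $n\geq2$, its coordinates include the matrix elements of the Virasoro operators up to level $n$. Choose $B\geq\max(2,3K)$ such that for $n>B$, the bound in Lemma \ref{lem:torus} is at most $2n/3$ for all $k$.

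Let $n>B$. We call the following vectors and covectors of level $n$ {\it standard}. In this list, $e$ and $e'$ are basis vectors of level less than $n$.
\begin{enumerate}[(a)]
\item The vectors $L_{-j}e$ and the covectors $e^*\circ L_j$, for $j\geq1$.
\item The level $n$ components of the vectors $\cY_\alpha(e,1)e'$ and of the covectors $\bra e^*,e',\cdot\,\ket_\alpha$, where $e$ and $e'$ have total level at most $2n/3$.
\end{enumerate}

\begin{lemma}\label{lem:span} For $n>B$, the standard vectors span each $M^k_n$, and the standard covectors span its dual. \end{lemma}

\begin{proof} Suppose that a covector annihilates all the standard vectors, or that a vector is annihilated by all the standard covectors. By (a), it is a primary vector of level $n$ in a simple module. By (b) and Lemma \ref{lem:sym}(1), it gives zero in the field slot against all pairs of total level at most $2n/3$. So it is zero by Lemma \ref{lem:torus}.
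\end{proof}

\begin{lemma}\label{lem:poly} Let $n>B$. Suppose that each of $x_1,x_2,x_3$ is either a standard element of level $n$, or a basis element of level less than $n$. Then $\bra x_1,x_2,x_3\ket_\alpha$ is a polynomial in $\mathbf{x}_{n-1}(V)$, and this polynomial does not depend on $V$. \end{lemma}

\begin{proof} We use induction on the number $\nu$ of standard arguments. The case $\nu=0$ is trivial.

Suppose that some argument is of type (b). Then the matrix element is one of the numbers $s(n)$ or $t(n)$ of \eqref{eq:stu}. The four external states are $e$ (or $e^*$), $e'$ and the other two arguments. Their total level is at most $8n/3$, and $3n>8n/3+K$. Apply Lemma \ref{lem:crossing} with $\ell_s=\ell_t=\ell_u=n$. It expresses our matrix element as a universal linear combination of products of two matrix elements, with intermediate states of level less than $n$. Each factor has at most $\nu-1$ standard arguments.

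Suppose that some argument is of type (a). We remove the Virasoro operator using the identities
\begin{align*}
[L_m,\cY(x,z)]&=\sum_{i\geq0}\binom{m+1}{i}z^{m+1-i}\cY(L_{i-1}x,z),\qquad \cY(L_{-1}x,z)=\partial_z\cY(x,z),\\
\cY(L_{-j}x,z)&=\frac1{(j-2)!}:\!\big(\partial_z^{j-2}Y(\omega,z)\big)\cY(x,z)\!:\qquad(j\geq2).
\end{align*}
In the last identity, the term $\cY(x,z)L_{-1}$ is rewritten as $L_{-1}\cY(x,z)-\partial_z\cY(x,z)$. In every resulting term, the argument $L_{-j}e$ or $e^*\circ L_j$ has been replaced by $e$ or $e^*$. Each of the other two arguments is either unchanged, or is moved to a lower level by a Virasoro operator. In the second case its coordinates are matrix elements with $\omega$ in the field slot. These have a standard argument only if the original argument was standard, which forces $\nu\geq2$. So every factor has at most $\nu-1$ standard arguments.
\end{proof}

\begin{lemma}\label{lem:param} Let $V^0$ be a framed vertex algebra, and let $n\geq B$. There is a Zariski open neighborhood $\Omega$ of $\mathbf{x}_B(V^0)$ in $\mathbb{A}_B$, and a morphism $\Theta:\Omega\to\mathbb{A}_n$, with the following property. Every framed $V$ with $\mathbf{x}_B(V)\in\Omega$ satisfies $\mathbf{x}_n(V)=\Theta(\mathbf{x}_B(V))$, after a change of its bases in levels above $B$. \end{lemma}

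\begin{proof} It suffices to pass from level $n-1$ to level $n$, for $n>B$. By Lemma \ref{lem:span}, we can choose standard vectors and covectors which form bases of each $M^k_n$ and its dual, for the algebra $V^0$. Their pairings are matrix elements with $\one$ in the field slot. By Lemma \ref{lem:poly}, they form a square matrix of polynomials in $\mathbf{x}_{n-1}$, which is invertible at $V^0$.

Let $V$ be any framed vertex algebra at which this matrix is invertible. The dimensions are fixed, so the same standard vectors form a basis for $V$. The dual basis is obtained from the chosen standard covectors by applying the inverse matrix. By Lemma \ref{lem:poly}, all matrix elements in this basis are given by fixed rational functions of $\mathbf{x}_{n-1}(V)$, whose denominators are powers of the determinants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}] Let $X\subset\mathbb{A}_B$ be the set of all points $\mathbf{x}_B(V)$, and let $V^0$ be a framed vertex algebra. Since $V^0$ is $C_2$-cofinite, there is $N\geq2$ with $V^0_n\subset C_2(V^0)$ for $n>N$. Take $N_1\geq B$ as in Lemma \ref{lem:window}.

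The condition that $V_n\subset C_2(V)$ for $N<n\leq N_1$ says that certain matrices of structure constants have full rank. It is therefore an open condition on $\mathbf{x}_{N_1}(V)$, and it does not depend on the bases. By Lemma \ref{lem:param}, it holds for all $V$ such that $\mathbf{x}_B(V)$ lies in some open neighborhood of $\mathbf{x}_B(V^0)$. By Lemma \ref{lem:window}, all these $V$ satisfy $V_n\subset C_2(V)$ for every $n>N$.

Every subset of $\mathbb{A}_B$ is quasi-compact in the Zariski topology. So finitely many such neighborhoods cover $X$, and we take the largest of the corresponding values of $N$. The finiteness of the number of types then follows from Theorem \ref{thm:A}.
\end{proof}

\section{Families of rational vertex algebras}\label{sect:families}

By a {\it flat family} of vertex algebras over $\operatorname{Spec}A$ we mean a vertex operator algebra over the ring $A$ whose weight spaces are finitely generated projective $A$-modules. A first-order deformation is a flat family over $\C[\epsilon]/(\epsilon^2)$.

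By Theorem \ref{thm:A}, it suffices to prove Theorem \ref{thm:C} for the members $V\neq\C$ of $\cS(r,C)$ with a given central charge and a given character $\chi_0$. Take $N\geq2$ as in Theorem \ref{thm:B}. Take $N_1\geq2N$ as in Lemma \ref{lem:compare}, for $D=\dim V_{\leq N}$.

Let $E$ be a fixed graded vector space of the same graded dimension as $V_{\leq N_1}$, with distinguished vectors $\one$ and $\omega$. Let $\mathbb{A}$ be the affine space of all collections of bilinear maps $E_a\times E_b\to E_n$, for $a,b,n\leq N_1$. An identification $V_{\leq N_1}\cong E$ which respects $\one$ and $\omega$ turns the products $u_{(j)}v$ into a point of $\mathbb{A}$. Let $X\subset\mathbb{A}$ be the set of all points obtained in this way, and let $\overline{X}$ be its closure, with the reduced structure. The connected group $G$ of graded automorphisms of $E$ fixing $\one$ and $\omega$ acts on $X$.

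A point $x\in X$ determines the vertex algebra $V_x$ from which it comes. Indeed, the straightening in the proof of Lemma \ref{lem:window} uses only the products recorded by $x$. So $x$ determines the vacuum component of every word. Since $V_x$ is simple, a combination of words is zero exactly when all its images under products of modes have zero vacuum component. Thus the isomorphism classes in question are the $G$-orbits in $X$.

\begin{lemma}\label{lem:family} Every $x_0\in X$ has an affine open neighborhood $\Omega=\operatorname{Spec}A$ in $\overline{X}$ which carries a flat family $\cV$ with the following properties.
\begin{enumerate}
\item $\cV_{\leq N_1}=A\otimes E$, with the tautological products.
\item Every fiber $W$ is simple and self-contragredient, has character $\chi_0$, and satisfies $W_n\subset C_2(W)$ for $n>N$.
\item The fiber at $x\in X\cap\Omega$ is $V_x$.
\end{enumerate}
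\end{lemma}

\begin{proof} Monomials of weight at most $N_1$, and the invariant form on $E$, are given by polynomials in the coordinates of $\mathbb{A}$. Choose $\Omega$ so that at each of its points the following three open conditions hold. A fixed set of monomials is a basis of $E$. The products $u_{(-2)}v$ span $E_n$ for $N<n\leq N_1$. The form on $E$ is nondegenerate.

Since $X\cap\Omega$ is dense in $\Omega$, the ring $A$ embeds in $\prod_{x\in X\cap\Omega}\C$. Let $\cV$ be the $A$-span of all words in the graded product $\prod_{x\in X\cap\Omega}V_x$. By the first condition, straightening can be carried out with coefficients in $A$. So $\cV$ is a vertex algebra over $A$ which is spanned by monomials and satisfies (1). In particular $\cV_0=A$, so the invariant forms of the $V_x$ define an $A$-valued invariant form on $\cV$. Let $\Gamma_n$ be its Gram matrix on the monomials of weight $n$. The form on each $V_x$ is nondegenerate, so $\cV_n$ is isomorphic to the image of $\Gamma_n$.

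For any $x\in\Omega$, let $W$ be the quotient of $\cV/\mathfrak{m}_x\cV$ by the radical of its form. It is simple and self-contragredient, and it is strongly generated in weights at most $N$. By the third condition, $W_{\leq N_1}=E$. By the second, $R_W$ vanishes in weights $N+1,\dots,2N$, and hence in all weights above $N$. So $\dim R_W\leq D$.

The dimension of $W_n$ is the rank of $\Gamma_n$ at $x$. This rank equals $\dim V_n$ on the dense set $X\cap\Omega$, so it is at most $\dim V_n$ everywhere. By Lemma \ref{lem:compare}, it equals $\dim V_n$ for all $n$ and all $x\in\Omega$. A matrix of constant rank over a reduced ring has an image which is locally a direct summand. So $\cV_n$ is projective, and its fiber at $x$ is $W_n$.
\end{proof}

\begin{lemma}\label{lem:constructible} The set $X$ is constructible. \end{lemma}

\begin{proof} Let $Z\subset\overline{X}$ be an irreducible closed set in which $X\cap Z$ is dense. It suffices to show that $X$ contains a nonempty open subset of $Z$. Choose $x_0\in X\cap Z$, and take $\cV$ as in Lemma \ref{lem:family}.

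By Nakayama's lemma, $\cV_n\subset C_2(\cV)$ for $n>N$. So the Zhu algebra of $\cV$ is spanned over $A$ by $\cV_{\leq N}$, and its fibers are the Zhu algebras of the fibers of $\cV$. On some nonempty open subset of $Z$, this algebra is locally free, and both the rank of its trace form and the dimension of its center are constant.

This open set meets $X$ in a dense subset. At the points of $X$, the Zhu algebra is semisimple with $r$ simple factors. Moreover, by Theorem \ref{thm:A}, the class of $\omega$ at these points is annihilated by a fixed polynomial whose roots are at least $(c-C)/24$. So the same statements hold on the whole open set. By Theorem \ref{thm:known}(4), every fiber over this set is strongly rational and belongs to $\cS(r,C)$. By Lemma \ref{lem:family}(1), the set lies in $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}] By Lemma \ref{lem:constructible}, $X$ is a finite union of locally closed subsets, each contained in one of the neighborhoods of Lemma \ref{lem:family}. Their disjoint union carries the required family.

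Suppose that $X$ has only countably many $G$-orbits. A complex variety is not a countable union of subvarieties of smaller dimension. So each irreducible component of $\overline{X}$ contains a dense orbit. After removing these orbits, we are left with a $G$-stable constructible set of smaller dimension. By induction, there are finitely many orbits.

Finally, suppose that $V_x$ is rigid. By Lemma \ref{lem:family}, a tangent vector to $\overline{X}$ at $x$ defines a first-order deformation of $V_x$. Restricting a trivialization of this deformation to $E$, we see that the vector is tangent to the orbit $Gx$. So $Gx$ and $\overline{X}$ have the same tangent space at $x$, and $Gx$ is open in $\overline{X}$. There are only finitely many open orbits.
\end{proof}

\begin{cor} The sets $\cS(r,C)$ are all finite if and only if there are only countably many strongly rational vertex algebras. This is the case if every strongly rational vertex algebra is rigid. \end{cor}

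\begin{remark} Consider the strongly rational vertex algebras whose simple modules have nonnegative weights. Each genus of such algebras is contained in some $\cS(r,c)$. So it has finitely many characters and finitely many strong generating types, and it is covered by finitely many connected families. In particular, this applies to the holomorphic vertex algebras of any given central charge. \end{remark}

\end{document}
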